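# Planar graphs of given odd girth: the exact fractional chromatic number and asymptotically optimal packings of T-joins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex planar graph of odd girth at least $2k+3$ has fractional chromatic number at most $(2k+1)n/(kn+1)$. For every $k$, equality holds for infinitely many $n$. This proves the fractional form of a conjecture of Naserasr. We also prove that every signed planar graph of negative girth $g$ has $g-o(g)$ pairwise disjoint signatures, where about $g/2$ was known. This is the asymptotic form of the conjecture of Guenin and Naserasr on projective cubes, which generalizes the Four Color Theorem. Finally, odd girth $2k+o(k)$ forces a homomorphism to the Kneser graph $K(2k+1,k)$. The proofs use neither the Four Color Theorem nor Grötzsch's theorem.

## 1. Introduction

How close to bipartite must a planar graph with no short odd cycle be? This question and its signed version lie behind Grötzsch's theorem and the bipartite analogue of Naserasr and Wang [22]. It is usually studied through homomorphisms to three nested targets,
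$$C_{2k+1}\subseteq K(2k+1,k)\subseteq PC(2k).$$
The Kneser graph $K(2k+1,k)$ has the $k$-subsets of a $(2k+1)$-set as vertices, with disjoint sets adjacent. The projective cube $PC(2k)$ is the $2k$-dimensional cube with antipodal vertices joined. A homomorphism to $K(2k+1,k)$ gives fractional chromatic number $\chi_f\le 2+1/k$.

The table lists the odd girth that suffices for each conclusion, for planar graphs and general $k$.

| Conclusion | Conjectured | Best previous bound known to us | This paper |
|---|---|---|---|
| maps to $C_{2k+1}$ | $4k+1$ (Jaeger–Zhang) | $4k+3$ [15, 20] | not improved |
| $\chi_f\le 2+1/k$ | $2k+3$ [19] | $4k+3$ [20] | $\mathbf{2k+3}$ |
| maps to $K(2k+1,k)$ | $2k+3$ [19]; see also [14] | $4k+3$ [20] | $\mathbf{2k+o(k)}$ |
| maps to $PC(2k)$ | $2k+1$ [12, 18] | $4k+1$ [3] | $\mathbf{2k+o(k)}$ |

The recent work of Jafari [15] and Naserasr [20] nearly settles the first row. In the other rows a factor of two remained. It cannot be removed by passing through odd cycles, since odd girth $4k-1$ does not force a homomorphism to $C_{2k+1}$ (see [14]). The recent proof of the Chen–Raspaud conjecture [25] gives the Kneser conclusion for planar graphs of girth at least $4k+2$. For $k=2$, odd girth $9$ was known to suffice [9].

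### Exact results

**Theorem A.** Let $k\ge1$. Every planar graph $G$ with $n\geq 2$ vertices and odd girth at least $2k+3$ satisfies
$$\chi_f(G)\le \frac{(2k+1)n}{kn+1}.$$
Equality is attained for every $n\equiv 2 \pmod{2k+1}$. In particular, the supremum of $\chi_f$ over these graphs is exactly $2+1/k$.

For $k=1$ the bound is $3-3/(n+1)$. Dvořák, Sereni and Volec [8] proved this for maximum degree at most four, and obtained $3-3/(3n+1)$ in general. The resulting sharp bound $\alpha(G)\ge (kn+1)/(2k+1)$ extends the Steinberg–Tovey theorem [24] to all odd girths.

A *signed graph* has a sign $+$ or $-$ on each edge. *Switching* at a vertex set reverses the signs on its cut. A *signature* is the set of negative edges after some switching. The sign of a closed walk is the product of its edge signs. The *negative girth* $g_-(G)$ is the length of a shortest negative cycle, or $\infty$ if there is none. We regard an ordinary graph as having all edges negative, so its negative girth is its odd girth.

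Theorem A follows from the next result, which also covers the signed bipartite classes of [22] with negative girth at least four.

**Theorem B.** Let $g\ge4$ be an integer, let $G$ be a simple triangle-free signed planar graph with $g_-(G)\ge g$, and let $a,b$ be distinct vertices. There is a random set $U\subseteq V(G)\setminus\{a,b\}$ that always meets every negative cycle and satisfies
$$\Pr(v\in U)\le \frac1{g-2}\qquad\text{for all }v.$$
In particular, some set of at most $(|V(G)|-2)/(g-2)$ vertices meets every negative cycle. This is sharp for every $g\ge5$.

### Asymptotic results

Every signature meets every negative cycle, so there are at most $g_-(G)$ pairwise disjoint signatures. The conjecture of Guenin and Naserasr says that $g_-(G)$ is attained when $G$ is planar and is either bipartite or all-negative. This is equivalent to the last row of the table together with its signed bipartite version. It is also equivalent to Seymour's conjecture that planar $r$-graphs are $r$-edge-colorable [18, 21]; see [1] for a survey.

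The case $g_-=3$ is the Four Color Theorem. The cases up to $g_-=8$ are known [13, 5, 2], and the case $g_-=6$ is the main ingredient of [22]. For general $g=g_-(G)$, the theorems of DeVos and Seymour [3] give $\lfloor g/3\rfloor$ disjoint signatures, and $\lfloor g/2\rfloor$ under the parity hypothesis of the conjecture.

**Theorem C.** There is an absolute constant $c$ such that every signed planar graph of negative girth at least $g$ has at least $g-cg^{56/57}$ pairwise disjoint signatures. Equivalently, a planar graph in which every $T$-cut has at least $g$ edges has that many edge-disjoint $T$-joins.

**Theorem D.** There is an absolute constant $c$ such that every planar graph of odd girth at least $2k+ck^{56/57}$ has a homomorphism to $K(2k+1,k)$, and hence to $PC(2k)$.

The leading terms are best possible. We have not optimized the exponent. We do not prove the exact integral conjectures or the Jaeger–Zhang conjecture.

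Theorem C needs no parity hypothesis, but its $T$-join form fails without planarity. Take $|T|=4$, and for each triple in $T$ add $m$ vertices adjacent to that triple. Every $T$-cut has at least $3m$ edges, but there are at most $2m$ disjoint $T$-joins.

Section 3 proves Theorems A and B. Sections 4–6 prove Theorems C and D and are independent of Section 3.

## 2. Preliminaries

Graphs are finite and may have loops and parallel edges unless called simple. Write $t_+=\max(t,0)$.

A signed graph is *balanced* if it has no negative cycle. To *contract* a balanced subgraph, we switch so that its edges are positive and then contract them. Every cycle of the resulting graph lifts to a cycle of the same sign.

Let $T$ be a vertex set of even size in a graph. A *$T$-join* is an edge set whose odd-degree vertices are exactly those of $T$. A *$T$-cut* is a cut $\delta(A)$ with $|A\cap T|$ odd. Every $T$-join meets every $T$-cut.

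**Theorem 2.1 (Edmonds and Johnson [10]).** If nonnegative edge weights $x_e$ give every $T$-cut weight at least $1$, then there is a random $T$-join $J$ with $\Pr(e\in J)\le x_e$ for every edge $e$.

Let $G$ be a connected signed plane graph with face set $F$ and dual $G^*$. For $A\subseteq F$, let $\partial A$ be the set of edges with exactly one side in $A$. It is a cut of $G^*$ and an edge-disjoint union of cycles of $G$. Call $A$ a *disc* if $A$ and $F\setminus A$ are both nonempty and connected in $G^*$. In that case $\partial A$ is a cycle.

Call $A$ *odd* if $\partial A$ contains an odd number of negative edges. Let $T$ be the set of faces $f$ for which $\{f\}$ is odd. Then $|T|$ is even, and $A$ is odd exactly when $|A\cap T|$ is odd. Moreover,
$$g_-(G)\ge g\quad\Longleftrightarrow\quad |\partial A|\ge g\ \text{ for every odd }A.$$
The signatures of $G$ are the $T$-joins of $G^*$. Theorem 2.1 therefore gives the following.

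**Corollary 2.2.** A signed planar graph of negative girth at least $h>0$ has a random signature containing each edge with probability at most $1/h$.

## 3. The exact results

Let $G,g,a,b$ be as in Theorem B. By adding bridges we may assume that $G$ is connected. Fix a plane embedding.

Define a multigraph $\Lambda$ on $F$ as follows. For each vertex $v\ne a,b$ and each pair of distinct faces incident with $v$, add an edge labelled $v$ between these faces. A *linking* is a set $L$ of edges of $\Lambda$ with distinct labels. Let $d_L(A)$ be the number of edges of $L$ with exactly one end in $A$.

We will find a random linking that crosses every odd set at least $g-2$ times in expectation. The use of $T$-joins through vertex–face incidences to meet odd cycles goes back to Fiorini, Hardy, Reed and Vetta [11].

### 3.1 Noncrossing cycles

Let $R$ be a tree with positive edge lengths and total length $\ell(R)$. Put
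$$\operatorname{ex}(R)=\ell(R)-\operatorname{diam}(R).$$
Each edge at a node $s$ determines a *branch* at $s$. Its *height* is the greatest length of a path that starts at $s$ with that edge. Let $n_R(s,t)$ be the number of branches at $s$ of height greater than $t$.

**Lemma 3.1.** $\displaystyle \operatorname{ex}(R)=\sum_{s\in V(R)}\int_0^\infty (n_R(s,t)-2)_+\,dt.$

*Proof.* The integral at $s$ is the sum of the heights of all branches at $s$ except the two highest. We may assume that $R$ has an edge. Root $R$ at the midpoint of a longest path, subdividing an edge if necessary. This changes neither side. At each other node, the branch containing the root is a highest branch.

Decompose $R$ into descending paths. Every branch at the root starts a path. At each other non-leaf node, the arriving path continues into a highest descending branch, and the other descending branches start new paths. The length of each path is the height of the branch that starts it. The two longest paths at the root have total length $\operatorname{diam}(R)$. The remaining paths give exactly the right-hand side. ∎

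Sets $A,B\subseteq F$ *cross* if $A\cap B$, $A\setminus B$, $B\setminus A$ and $F\setminus(A\cup B)$ are all nonempty.

**Lemma 3.2.** Let $\mathcal A$ be a family of pairwise noncrossing discs with weights $y_A>0$. Some linking $L$ satisfies
$$\sum_{A\in\mathcal A} y_A\,d_L(A)\ge\sum_{A\in\mathcal A} y_A\,(|\partial A|-2).$$

*Proof.* Merge complementary members of $\mathcal A$, adding their weights. Take the standard tree representation of a noncrossing family. It consists of a tree $S$, with one edge $e_A$ for each $A\in\mathcal A$, and a map $\pi:F\to V(S)$ such that the two components of $S-e_A$ have preimages $A$ and $F\setminus A$. Give $e_A$ length $y_A$.

For $v\in V(G)$, let $S_v$ be the smallest subtree containing $\pi(f)$ for all faces $f$ incident with $v$. Then $e_A\in S_v$ exactly when $v$ lies on the cycle $\partial A$. Hence
$$\sum_v\ell(S_v)=\sum_A y_A|\partial A|.\tag{1}$$

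Fix a node $s$ of $S$ and $t\ge0$, and put $N=n_S(s,t)$. The preimages $B_1,\dots,B_N$ of the corresponding components of $S-s$ are disjoint discs. Let $m_v$ be the number of sets $B_i$ that contain a face incident with $v$.

The dual edges and the vertex–face incidences can be drawn together without crossings. Contracting each connected set $B_i$ shows that the simple bipartite incidence graph between the $B_i$ and $V(G)$ is planar. If $p\ge1$ vertices have $m_v\ge3$, then Euler's formula bounds the sum of $m_v$ over these vertices by $2(p+N)-4$. So in all cases
$$\sum_v(m_v-2)_+\le 2(N-2)_+.$$
Whenever $s\in S_v$, we have $n_{S_v}(s,t)\le m_v$. Integrating over $t$, summing over $s$, and applying Lemma 3.1 gives
$$\sum_v \operatorname{ex}(S_v)\le 2\operatorname{ex}(S).$$
Together with (1), this yields
$$\sum_v\operatorname{diam}(S_v)\ge\sum_A y_A(|\partial A|-2)+2\operatorname{diam}(S).$$
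The terms for $a$ and $b$ total at most $2\operatorname{diam}(S)$. For every other $v$ with $\operatorname{diam}(S_v)>0$, choose two faces at $v$ whose images realize that diameter, and put the corresponding edge labelled $v$ into $L$. Then $\sum_A y_Ad_L(A)=\sum_{v\ne a,b}\operatorname{diam}(S_v)$, and the lemma follows. ∎

### 3.2 From cycles to arbitrary cuts

Lemma 3.2 applies only to discs. To reduce to that case, we impose a requirement on sets that are not odd as well. For $\emptyset\ne A\subsetneq F$, put
$$r(A)=\begin{cases}g-2&\text{if $A$ is odd},\\ 2&\text{otherwise.}\end{cases}$$
Every cycle of $G$ has length at least four, so $r(A)\le|\partial A|-2$.

**Lemma 3.3.** There is a random linking $L$ with $\mathbb E\,d_L(A)\ge r(A)$ for all $\emptyset\ne A\subsetneq F$.

*Proof.* Suppose not. By Farkas' lemma there are weights $y_A\ge0$ such that
$$\sum_A y_A\bigl(d_L(A)-r(A)\bigr)\le-1\quad\text{for every linking }L.\tag{2}$$
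Choose $M$ so that some solution has $\sum_A y_A|\partial A|\le M$. The solutions satisfying this bound form a compact set. Among them, first maximize $\sum_A y_A$, and subject to that minimize $\sum_A y_A|A||F\setminus A|$. We show that the support of $y$ consists of noncrossing discs.

*Every set in the support is a disc.* Suppose that $y_A>0$ and $A$ is not a disc. Let $K_1,\dots,K_m$ be the components of $G^*[A]$ and $G^*[F\setminus A]$, taken together. Then $m\ge3$. These components correspond to the faces of the plane graph formed by $\partial A$.

All degrees in $\partial A$ are even. Let $p$ be the number of its vertices of degree at least four. Euler's formula gives
$$m\ge |\partial A|-|V(\partial A)|+2\ge p+2.$$
Suppose that an edge of a linking joins two different components $K_i$ but does not cross $A$. Then its label is one of these $p$ vertices. Consequently
$$\tfrac12\sum_i d_L(K_i)\le d_L(A)+m-2.$$
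If $A$ is odd, then $A$ and $F\setminus A$ each contain an odd component. Since $g\geq 4$, in either case
$$\tfrac12\sum_i r(K_i)\ge r(A)+m-2.$$
Also $\frac12\sum_i|\partial K_i|=|\partial A|$. Remove the weight $y_A$ from $A$ and add $y_A/2$ to each $K_i$. This preserves (2) and the bound $M$, and it increases the total weight. That is a contradiction.

*No two sets in the support cross.* Suppose that $A$ and $B$ do. All our set functions are invariant under complementation. So, replacing $B$ by its complement if necessary, we may assume that $A\cap B$ is odd whenever both $A$ and $B$ are odd. Checking parities now gives
$$r(A\cap B)+r(A\cup B)\ge r(A)+r(B).$$
Move a small positive weight from each of $A,B$ to each of $A\cap B,A\cup B$. Cut functions are submodular, so (2) and the bound $M$ are preserved. The total weight is unchanged, while $\sum_A y_A|A||F\setminus A|$ strictly decreases. This is again a contradiction.

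Lemma 3.2 now gives a linking with $\sum_A y_Ad_L(A)\ge\sum_A y_Ar(A)$, contrary to (2). ∎

### 3.3 The upper bounds

*Theorem B.* Take $L$ from Lemma 3.3, and give each edge $e$ of $\Lambda$ the weight $x_e=\Pr(e\in L)/(g-2)$. Every $T$-cut of $\Lambda$ has weight at least one. Let $J$ be the random $T$-join from Theorem 2.1, and let $U$ be the set of labels of its edges.

The edges with any given label have total weight at most $1/(g-2)$. Hence $\Pr(v\in U)\le1/(g-2)$. The faces inside a negative cycle form an odd set, so some edge of $J$ joins an inside face to an outside face. Its label lies on the cycle. ∎

*Theorem A.* We may assume that $G$ is simple. Apply Theorem B with $g=2k+3$ and a uniformly random pair $\{a,b\}$. The graph $G-U$ is bipartite. Let $I$ be one of the two sides of a bipartition, chosen by a fair coin. Then $I$ is independent, and
$$\Pr(v\in I)\ge\frac12\left(1-\frac{n-2}{(2k+1)n}\right)=\frac{kn+1}{(2k+1)n}$$
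for every $v$. The reciprocal of this number bounds $\chi_f(G)$. ∎

### 3.4 Sharpness

The construction below is a subdivided version of the known triangle-free examples [16, 6]. Fix $g\ge5$. We construct signed planar graphs $G_m$ of negative girth $g$, with $(g-2)m+2$ vertices. Each has a distinguished path $P$ of length $g-2$ whose internal vertices have degree two. Let $G_1$ be a negative $g$-cycle.

Given $G_m$, let $p,p'$ be the ends of $P$. Delete the interior of $P$, and add:

- a $4$-cycle $p\,u_1\,w\,u_2$;
- a $u_1$–$u_2$ path $P'$ of length $g-2$ inside this cycle;
- a $w$–$p'$ path of length $g-4$.

Choose signs so that the two new $p$–$p'$ paths of length $g-2$ have the sign of $P$, and the two new $g$-cycles through $P'$ are negative. The other new $p$–$p'$ paths have length $2g-4>g$, so the negative girth remains $g$. This is $G_{m+1}$, with distinguished path $P'$. For even $g$ these graphs are bipartite. For odd $g$ we may take all edges negative.

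*Theorem B.* Let $U$ meet all negative cycles of $G_{m+1}$. It contains a new vertex on the cycle formed by $P'$ and $w$.

If $U$ contains at least two new vertices, replace them by one internal vertex of $P$. If it contains exactly one, delete that vertex. In the second case, either $p\in U$ or one of the short $p$–$p'$ paths has no internal vertex in $U$. So in both cases we obtain a smaller set meeting all negative cycles of $G_m$. By induction, $G_m$ requires at least $m$ vertices, which matches the bound.

*Theorem A.* Let $g=2k+3$. The new vertices can be partitioned into a cycle on $2k+3$ vertices and a path on $2k-2$ vertices. An independent set $I$ therefore contains at most $2k$ of them. If $p,p'\in I$, the available new vertices form paths on $2k$ and $2k-2$ vertices, so $I$ contains at most $2k-1$ of them.

The old part of $I$ extends in $G_m$ by $k-1$ internal vertices of $P$ if $p,p'\in I$, and by $k$ otherwise. Hence $\alpha(G_{m+1})\le\alpha(G_m)+k$. With $n=(2k+1)m+2$, we obtain
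$$\alpha(G_m)\le km+1=\frac{kn+1}{2k+1}.$$
Since $\chi_f\ge n/\alpha$, equality holds in Theorem A. For $n=2$, take $K_2$. ∎

## 4. Mapping a planar graph to a subdivision

Write $G\rightsquigarrow H$ if, after switching $G$, there is a map $\phi:V(G)\to V(H)$ such that each edge $uv$ satisfies one of the following:

- it is sent to an edge $\phi(u)\phi(v)$ of the same sign;
- it is positive and $\phi(u)=\phi(v)$, in which case it is *collapsed*.

This relation is transitive and is unaffected by switching $H$. The map $\phi$ does not increase distances. The preimage of a signature of $H$ is a signature of $G$. Contracting a balanced subgraph is an example of such a map.

Let $H^{(q)}$ be obtained by replacing each edge of $H$ by a path of length $q$ and the same sign, called its *thread*. The vertices of $H$ are the *branch vertices*.

**Theorem 4.1.** Let $G$ be a signed planar graph with $g_-(G)\ge g$. Let $q\geq 1$ be an integer, and suppose that $x=2g/(2q+1)\ge400^2$. Then $G\rightsquigarrow H^{(q)}$ for some signed planar graph $H$ with $g_-(H)\ge x-204\sqrt x$.

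Thus, for $1\ll q\ll g$, we may replace $G$ by a graph made of threads of length $q$ while losing only a small fraction of the negative girth.

### 4.1 Graphs with no short cycles

The next lemma is the dual form of the planar thin tree construction of Oveis Gharan and Saberi [23].

**Lemma 4.2.** A connected planar graph of girth at least $\gamma$ has a spanning tree such that any two non-tree edges are at distance at least $\gamma/10-1$.

*Proof.* While a cycle remains, consider the $2$-core of the current graph. If it is a cycle, delete one of its edges and stop.

Otherwise, suppress the degree-two vertices of the core. The resulting plane multigraph has minimum degree at least three. It therefore has a face of length at most five, and hence a cycle with at most five edges. One edge of this cycle represents a path $P$, possibly closed, of length at least $\gamma/5$. Delete a middle edge $e$ of $P$. The graph stays connected.

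Edges deleted later lie in the new $2$-core. Any remaining path from an end of $e$ to that core must follow $P$ to one of its ends. Thus the deleted edges are at distance at least $\gamma/10-1$ in the final tree. In the original graph, a shortest path between a closest pair of non-tree edges uses only tree edges. The same bound therefore holds there. ∎

**Lemma 4.3.** Let $G$ be a connected signed planar graph with girth at least $\gamma\ge400q$ and $g_-(G)\ge g$. Let $o\in V(G)$. Then $G\rightsquigarrow H^{(q)}$, with $o$ sent to a branch vertex, for some signed planar $H$ with
$$g_-(H)\ge g\left(\frac1q-\frac{200}\gamma\right).$$

*Proof.* Root the tree from Lemma 4.2 at $o$. Call a tree edge *special* if the depth of its lower end is divisible by $q$. Deleting the special edges divides the tree into *cells*. Let $Z$ be the set of special edges whose lower cell contains no end of a non-tree edge.

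We first show that every cycle $C$ satisfies
$$|C\cap Z|\ge|C|\left(\frac1q-\frac{200}\gamma\right).\tag{3}$$
Divide $C$ into at most $26|C|/\gamma$ paths of length at most $\gamma/20$. Let $P$ be one of them. Since $\gamma/20+2q<\gamma/10-1$, at most one non-tree edge is within distance $q$ of $P$.

It follows that $P$ consists of at most one non-tree edge and at most four tree paths along which depth is monotone. So $P$ contains at least $(|P|-1)/q-4$ special edges. At most two of these lie outside $Z$, because their lower cells are distinct and must each contain an end of the one nearby non-tree edge. Thus $|P\cap Z|\ge|P|/q-7$. Summing proves (3).

By (3), $G-Z$ is a forest. Switch its edges to be positive and contract them. Call the result $H$, and write $[v]$ for the image of $v$. The bound on $g_-(H)$ follows from (3).

For $e\in Z$, number the vertices of its thread $0,\dots,q$, starting from the image of its upper end. Put the sign of $e$ on the first edge and make the other edges positive. If $v$ lies in the cell below $e\in Z$, at tree distance $i$ from the top of that cell, send $v$ to vertex $i+1$ of this thread. Send every other vertex $v$ to $[v]$.

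Every vertex $v$ of depth congruent to $q-1$ modulo $q$ is sent to $[v]$. Hence each $e\in Z$ goes to the first edge of its thread. Tree edges in the cell below $e$ go to the other edges of that thread. All remaining edges are collapsed. ∎

### 4.2 Short positive cycles

We need the folding lemma of Klostermeyer and Zhang [17] in its signed bipartite form [21]. We include the standard cut proof; compare [20].

**Lemma 4.4.** Let $G$ be a connected bipartite signed plane graph with $g_-(G)\ge g$. Suppose that a face $f$ is bounded by a cycle $C$ of positive edges. The edges of $C$ can be glued in pairs across $f$ so that $C$ becomes a tree with $|C|/2$ edges and the resulting graph is plane and bipartite, with negative girth at least $g$.

*Proof.* We may take $g$ to be an even integer. If $|C|=2$, identify its two edges. Otherwise it suffices to glue two consecutive edges, identifying their other ends, and apply induction.

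Let $f_1,f_2,\dots$ be the faces across the consecutive edges $e_1,e_2,\dots$ of $C$. Gluing $e_i$ to $e_{i+1}$ does not change which sets of faces are odd. For $A\not\ni f$, it decreases $|\partial A|$ by two if $f_i,f_{i+1}\in A$, and otherwise leaves it unchanged.

Call $A\not\ni f$ *tight* if it is odd and $|\partial A|=g$. All boundaries have even size. So if no gluing works, every pair $f_i,f_{i+1}$ lies in a tight set.

Suppose that tight sets $A,B$ both contain $f_i$. The edge $e_i$ shows that
$$|\partial(A\setminus B)|+|\partial(B\setminus A)|\le2g-2.$$
The two differences cannot both be odd. Hence $A\cap B$ and $A\cup B$ are odd, and by submodularity $A\cup B$ is tight. Taking successive unions gives a tight set containing every $f_i$. Adding $f$ produces an odd set with smaller boundary, a contradiction. ∎

**Proposition 4.5.** If $G$ is a bipartite signed planar graph with $g_-(G)\ge g$ and $x=g/q\ge400^2$, then $G\rightsquigarrow H^{(q)}$ for some signed planar $H$ with $g_-(H)\ge x-204\sqrt x$.

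*Proof.* Fix $g$ and $q$, and put
$$\gamma=q\sqrt x,\qquad \rho=\lceil\sqrt x\,\rceil+1,\qquad R=\rho q\ge\gamma+q.$$
We use induction on the number of edges, and may assume that $G$ is connected. If its girth is at least $2\gamma$, apply Lemma 4.3.

Otherwise fix a plane embedding, and choose a cycle $C$ of length less than $2\gamma$ whose interior is minimal under inclusion. Since $2\gamma<g$, we can switch so that all edges of $C$ are positive. Let $D$ be the subgraph in the closed disc bounded by $C$.

*The inside.* Every cycle of $D$ other than $C$ has length at least $2\gamma$. Any two vertices of $C$ are joined by an arc of length less than $\gamma$. Hence a path through the interior with both ends on $C$ has length greater than $\gamma$, and greater than $g-\gamma$ if it is negative. It follows that:

- distances between vertices of $C$ are the same in $C$ and in $D$;
- $D/C$ has girth at least $\gamma$ and negative girth at least $g-\gamma$.

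Lemma 4.3 gives $D\rightsquigarrow D/C\rightsquigarrow H_0^{(q)}$, with $C$ sent to a branch vertex $o$, and
$$g_-(H_0)\ge(g-\gamma)(1/q-200/\gamma)\ge x-201\sqrt x.$$
This exceeds $2\rho+1$, so the ball of radius $\rho$ about $o$ induces a balanced subgraph of $H_0$. Contract it to $o$, obtaining $H_1$. A negative cycle of $H_1$ lifts to a negative closed walk with at most $2\rho$ additional edges. Therefore $g_-(H_1)\ge x-204\sqrt x$.

The resulting map $\phi:D\rightsquigarrow H_1^{(q)}$ sends every vertex within distance $R$ of $C$ to $o$. After the switching used by $\phi$, all edges between such vertices are positive. In particular, that switching is constant on $C$. By complementing it if necessary, we may assume that it switches no vertex of $C$. Apply it to $G$.

*The outside.* Delete the interior of $C$ and apply Lemma 4.4. We obtain a graph $G'$ with fewer edges than $G$, in which $C$ has become a positive tree with fewer than $\gamma$ edges. By induction, $G'\rightsquigarrow H_2^{(q)}$ for a planar $H_2$ with $g_-(H_2)\ge x-204\sqrt x$.

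Attach a new positive pendant path of length $q$ to this tree. Let $s$ be its free end, $Q$ the enlarged tree, and $G''$ the enlarged graph. The map extends to $G''\rightsquigarrow H_2^{(q)}$ with $s$ sent to a branch vertex. Every vertex of $Q$ is within distance $R$ of $s$ in $Q$.

*Joining the two maps.* The folding map $\psi:V(C)\to V(Q)$ does not increase distances measured in $D$. We extend it to $V(D)$, one vertex at a time, keeping this property. For a new vertex $v$, consider the balls in $Q$ with centers $\psi(u)$ and radii $d_D(u,v)$, over all vertices $u$ already mapped. They intersect pairwise. By the Helly property for subtrees they have a common vertex, which we take as $\psi(v)$.

For $v\in V(D)$ with $d_D(v,C)\le R$, let $\psi'(v)$ be the vertex on the $s$–$\psi(v)$ path in $Q$ whose distance from $s$ is
$$\min\{d_Q(s,\psi(v)),\ R-d_D(v,C)\}.$$
For adjacent $u,v$, the vertices $\psi(u),\psi(v)$ lie on a common path starting at $s$, and the displayed quantities differ by at most one. So $\psi'(u),\psi'(v)$ are equal or adjacent. Moreover, $\psi'=\psi$ on $C$, and $\psi'(v)=s$ when $d_D(v,C)=R$.

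Join $G''$ and $H_1^{(q)}$ by identifying $s$ with $o$. Map $G$ to this graph by using:

- the folding map outside and on $C$;
- $\psi'$ on the vertices of $D$ within distance $R$ of $C$;
- $\phi$ on the vertices of $D$ at distance at least $R$ from $C$.

The maps agree on their overlaps, and every edge lies in one of the three parts. In the middle part all edges are positive, as are those of $Q$. So this is a valid map.

Composing with $G''\rightsquigarrow H_2^{(q)}$ gives $G\rightsquigarrow H^{(q)}$, where $H$ consists of $H_1$ and $H_2$ joined at one vertex. This graph is planar and has the required negative girth. ∎

*Proof of Theorem 4.1.* The graph $G^{(2)}$ is bipartite and has negative girth at least $2g$. Proposition 4.5 gives $G^{(2)}\rightsquigarrow H^{(2q+1)}$ with the required bound on $g_-(H)$.

Put the sign of each thread on its second edge, and contract the odd-numbered edges of all threads. The result is $H^{(q)}$. The surviving edges form a matching in $H^{(2q+1)}$.

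Each edge of $G$ corresponds to a walk of length at most two in $H^{(2q+1)}$. Such a walk uses no surviving edge, or one surviving edge once, or the same surviving edge forward and back. In the first and third cases, the edge of $G$ is positive and is collapsed. In the second case, it maps to an edge of the same sign. Thus $G\rightsquigarrow H^{(q)}$. ∎

## 5. Rounding a random cut

**Theorem 5.1.** There is an absolute constant $c_0$ with the following property. Let $H$ be planar, let $f:V(H)\to\{\pm1\}$ be a random function, and let $m\ge1$ be an integer. There are functions $f_1,\dots,f_m:V(H)\to\{\pm1\}$ such that, for every edge $uv$,
$$\Bigl|\,\#\{i:f_i(u)\ne f_i(v)\}-m\Pr\bigl(f(u)\ne f(v)\bigr)\Bigr|\le c_0\,m^{18/19}.$$

The bound does not depend on the size of $H$. For any list of functions and any pair $u,v$, call the corresponding left-hand side the *error* of that pair. We may assume that $H$ is simple.

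A graph has *treedepth* at most $d$ if there is a rooted forest on its vertices such that every edge joins an ancestor to a descendant, and every root-to-leaf path has at most $d$ vertices. By treating components separately and recursing, we can choose the forest so that each vertex $v$ together with its descendants induces a connected subgraph $D_v$.

**Lemma 5.2.** If $H$ is planar and has treedepth at most $d$, then for every $s\geq 1$ there is a list of $s$ functions with error $O\bigl(d^{3/2}\sqrt{s\log(2d)}\bigr)$ on every edge.

*Proof.* Call $v$ *light* if $D_v$ has at most two neighbors outside $D_v$. All roots are light.

Suppose that a vertex has $p\geq 1$ children that are not light. Contract the subgraph $D_v$ of each such child. The neighbors of the contracted vertices lie on one root path, which has at most $d$ vertices. Euler's formula for bipartite planar graphs gives $3p\le2(p+d)-4$. Hence $p\le2d$.

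Cut the forest immediately above each light vertex. Each resulting piece $P$ has at most $(2d)^d$ vertices. If $v$ is its top vertex, let $B_P$ be the set of outside neighbors of $D_v$, and put $W_P=P\cup B_P$. Then:

- $|B_P|\le2$ and $|W_P|\le N:=(2d)^d+2$;
- if $P'$ is a child piece of $P$, then $B_{P'}\subseteq W_P$;
- every edge has both ends in some $W_P$.

Put $E=\sqrt{s\ln N}$. For $s$ independent copies of $f$, Hoeffding's inequality shows that a given pair has error greater than $E$ with probability at most $2/N^2$. So for each piece $P$ there is a *local list* of $s$ functions on $W_P$ with error at most $E$ on every pair.

We combine the local lists from the top down, giving the root pieces level one. We maintain error at most $2jE$ on all pairs in $W_P$ when $P$ has level $j$.

When we reach $P$, the global functions are already defined on $B_P$. Suppose that $|B_P|=2$. The numbers of local and global functions that distinguish these two vertices differ by at most $(2j-1)E$. Permuting the local list and negating some of its functions changes no error. By doing so, we can make the two lists agree on $B_P$ at all but $(2j-1)E$ indices. If $|B_P|\le1$, we can make them agree at every index.

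Now define the global functions on $P$ by the local list. All errors on $W_P$ are at most $2jE$. There are at most $d$ levels, so every edge has error at most $2dE$. ∎

The next lemma follows the layering method of Dvořák and Sereni [7]. We give the proof because we need a bound on the number of sets. It uses the product structure theorem [4]: every simple planar graph is a subgraph of a strong product $Q\boxtimes P\boxtimes K_3$, where $Q$ has treewidth at most three and $P$ is a path.

**Lemma 5.3.** For every integer $a\ge2$ and every planar graph $H$, there is a list of $a^4$ vertex sets $X$ such that each vertex belongs to at most $4a^3$ of them and every $H-X$ has treedepth at most $3a^4$.

*Proof.* We first prove a claim about a chordal graph $Q$ of treewidth at most $t$. There are functions $\lambda_1,\dots,\lambda_t:V(Q)\to\mathbb Z_a$ such that, for any $r_1,\dots,r_t\in\mathbb Z_a$, deleting all vertices $v$ with $\lambda_i(v)=r_i$ for some $i$ leaves treedepth at most $a^t$.

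For $t=0$ this is clear. Otherwise assume that $Q$ is connected, take breadth-first layers, and let $\lambda_t$ be the layer number modulo $a$. Each layer is chordal and has treewidth at most $t-1$. Indeed, the first layer is a single vertex, and for any other layer, contracting the earlier layers gives a vertex adjacent to all of it. Define the other functions on each layer by induction.

The neighbors in one layer of a connected subgraph of the later layers form a clique. Otherwise two nonadjacent such neighbors would be joined by a shortest path through earlier layers and a shortest path through later layers. These paths would form a chordless cycle of length at least four.

After the deletions, any $b$ consecutive layers have treedepth at most $ba^{t-1}$. To see this, take a forest for the first of these layers. The neighbors there of each component of the other $b-1$ layers form a clique, so they lie on one root path. Attach an inductively chosen forest for that component below this path. Since every $a$-th layer is deleted, the claim follows.

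Now write $H\subseteq Q\boxtimes P\boxtimes K_3$, adding edges so that $Q$ is chordal of treewidth at most three. Number the vertices of $P$ consecutively. For each $(r_0,r_1,r_2,r_3)\in\mathbb Z_a^4$, let $X$ consist of the vertices $(u,j,z)$ for which $j\equiv r_0 \pmod a$ or some $\lambda_i(u)=r_i$. Each vertex lies in at most $4a^3$ of these sets.

Every component of $H-X$ projects into a graph of treedepth at most $a^3$, with at most $3a$ vertices over each vertex. Its treedepth is therefore at most $3a^4$. ∎

*Proof of Theorem 5.1.* We may assume that $m\ge2^{19}$. Put $a=\lfloor m^{1/19}\rfloor$, $d=3a^4$ and $s=\lfloor m/a^4\rfloor$.

For each set $X$ from Lemma 5.3, apply Lemma 5.2 to $H-X$, and extend the $s$ functions arbitrarily to $X$. Concatenate these lists, and add fewer than $a^4$ arbitrary functions to reach $m$.

An edge meets at most $8a^3$ of the sets $X$. Its total error is at most
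$$8a^3s+a^4\cdot O\bigl(d^{3/2}\sqrt{s\log d}\bigr)+a^4
=O\bigl(m/a+a^8\sqrt{m\log a}\bigr)=O(m^{18/19}).\qquad∎$$

**Corollary 5.4.** If $H$ is a signed planar graph with $g_-(H)\ge h>0$, then for every $m\geq 1$ it has a list of $m$ signatures in which each edge occurs at most $m/h+c_0m^{18/19}$ times.

*Proof.* Represent the random signature of Corollary 2.2 by a random switching function $f:V(H)\to\{\pm1\}$. A positive edge $uv$ is in the signature when $f(u)\ne f(v)$, and a negative edge is in it when $f(u)=f(v)$. Apply Theorem 5.1. ∎

## 6. Proofs of Theorems C and D

Let $G$ be a signed planar graph with $g_-(G)\ge g$. By increasing the constants in the theorems, we may assume that $g$ is large. Put
$$q=\lceil g^{55/57}\rceil,\qquad x=\frac{2g}{2q+1},\qquad h=x-204\sqrt x.$$
Then $h=O(g^{2/57})$ and $g\geq qh\geq g-O(g^{56/57})$. Theorem 4.1 gives $G\rightsquigarrow H^{(q)}$ with $H$ planar and $g_-(H)\ge h$.

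For an integer $b$ with $q/3\le b\le q$, put
$$m(b)=\bigl\lfloor h\,(b-c_0g^{18/19})\bigr\rfloor=hb-O(g^{56/57}).$$
Since $m(b)\le g$, Corollary 5.4 gives $m(b)$ signatures of $H$ that use each edge at most $b$ times.

A signature of $H$ gives a signature of $H^{(q)}$ by choosing any one edge on the thread of each of its edges.

**Theorem C.** Take $b=q$. On each thread, choose different edges for different signatures. This gives $g-O(g^{56/57})$ pairwise disjoint signatures of $H^{(q)}$. Their preimages are pairwise disjoint signatures of $G$. The statement about $T$-joins follows by planar duality. ∎

**Theorem D.** Now let $G$ be an ordinary graph, and take $b=\lfloor(q-1)/2\rfloor$. Let $k\le m(b)$, where $m(b)=g/2-O(g^{56/57})$. Keep $k$ of the signatures. On each thread, assign them different edges among those numbered $2,4,\dots,2b$. These edges form a matching that avoids the branch vertices.

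Let $E_1,\dots,E_k$ be the resulting signatures of $G$. Their vertex sets are pairwise disjoint and lie in the preimage $W$ of the non-branch vertices. The graph $G[W]$ maps to a forest, so it is balanced, and hence bipartite. Let $I$ be one side of a bipartition of $G[W]$. Let $I_i$ be the set of vertices of $I$ incident with $E_i$.

The sets $I_i$ are disjoint and their union is independent. Each $I_i$ meets every edge of $E_i$, and therefore every odd cycle. Choose a proper $2$-coloring $c_i$ of $G-I_i$.

Use the $2k+1$ colors in $(\{1,\dots,k\}\times\{1,2\})\cup\{*\}$. Give $v$ the color $(i,c_i(v))$ for each $i$ with $v\notin I_i$, and give it $*$ if it belongs to some $I_i$. Every vertex receives exactly $k$ colors, and adjacent vertices receive disjoint sets. This is a homomorphism to $K(2k+1,k)$.

Finally, the condition $k\le m(b)$ holds for $g=\lceil 2k+ck^{56/57}\rceil$ when $c$ is a sufficiently large absolute constant. ∎

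## References

1. M. Chen, R. Naserasr, A. Sarti, *Signed projective cubes, a homomorphism point of view*, arXiv:2406.10814.
2. M. Chudnovsky, K. Edwards, K. Kawarabayashi, P. Seymour, *Edge-colouring seven-regular planar graphs*; M. Chudnovsky, K. Edwards, P. Seymour, *Edge-colouring eight-regular planar graphs*. Both in J. Combin. Theory Ser. B 115 (2015).
3. M. DeVos, P. Seymour, *Packing T-joins*.
4. V. Dujmović, G. Joret, P. Micek, P. Morin, T. Ueckerdt, D. R. Wood, *Planar graphs have bounded queue-number*, J. ACM 67 (2020).
5. Z. Dvořák, K. Kawarabayashi, D. Král', *Packing six T-joins in plane graphs*, J. Combin. Theory Ser. B 116 (2016).
6. Z. Dvořák, T. Masařík, J. Musílek, O. Pangrác, *Triangle-free planar graphs with the smallest independence number*, J. Graph Theory 90 (2019).
7. Z. Dvořák, J.-S. Sereni, *On fractional fragility rates of graph classes*, Electron. J. Combin. 27 (2020).
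8. Z. Dvořák, J.-S. Sereni, J. Volec, *Fractional coloring of triangle-free planar graphs*, arXiv:1402.5331.
9. Z. Dvořák, R. Škrekovski, T. Valla, *Planar graphs of odd-girth at least 9 are homomorphic to the Petersen graph*, SIAM J. Discrete Math. 22 (2008).
10. J. Edmonds, E. L. Johnson, *Matching, Euler tours and the Chinese postman*, Math. Program. 5 (1973).
11. S. Fiorini, N. Hardy, B. Reed, A. Vetta, *Approximate min–max relations for odd cycles in planar graphs*, Math. Program. 110 (2007).
12. B. Guenin, *Packing odd circuit covers: a conjecture*, manuscript.
13. B. Guenin, *Packing T-joins and edge colouring in planar graphs*, manuscript.
14. X. Hu, J. Li, *Circular coloring and fractional coloring in planar graphs*, arXiv:2007.00182.
15. A. Jafari, *The modular Nash–Williams theorem*, arXiv:2610.07034.
16. K. F. Jones, *Minimum independence graphs with maximum degree four*, in Graphs and Applications, Wiley, 1985.
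17. W. Klostermeyer, C.-Q. Zhang, *$(2+\epsilon)$-coloring of planar graphs with large odd-girth*, J. Graph Theory 33 (2000).
18. R. Naserasr, *Homomorphisms and edge-colourings of planar graphs*, J. Combin. Theory Ser. B 97 (2007).
19. R. Naserasr, *Mapping planar graphs into projective cubes*, J. Graph Theory 74 (2013).
20. R. Naserasr, *Jaeger conjecture and Jaeger-Zhang conjecture*, arXiv:2611.08862.
21. R. Naserasr, E. Rollová, É. Sopena, *Homomorphisms of planar signed graphs to signed projective cubes*, Discrete Math. Theor. Comput. Sci. 15 (2013).
22. R. Naserasr, Z. Wang, *Signed bipartite circular cliques and a bipartite analogue of Grötzsch's theorem*, arXiv:2109.12618.
23. S. Oveis Gharan, A. Saberi, *The asymmetric traveling salesman problem on graphs with bounded genus*, SODA 2011.
24. R. Steinberg, C. A. Tovey, *Planar Ramsey numbers*, J. Combin. Theory Ser. B 59 (1993).
25. Q. Wu, Y. Lu, *A proof of the Chen–Raspaud conjecture*, arXiv:2608.15257.
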